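\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\BPn}{BP\langle n\rangle}
\newcommand{\ff}{\mathit{ff}}
\newcommand{\bphi}{\bar\varphi}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\Tot}{Tot}
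\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\trf}{trf}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cok}{cok}

\title[Quotients and fraction fields of $BP\langle n\rangle$]{Algebraic $K$-theory of quotients and fraction fields of truncated Brown--Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the syntomic cohomology modulo $(p,v_1,\dots,v_n)$ of the quotient of $\BPn$ by any subset of $p,v_1,\dots,v_{n-1}$, and of the iterated cofibers of transfer maps between quotients, at all primes and heights. We prove that the motivic spectral sequence collapses whenever the Smith--Toda complex $V(n)$ exists. In particular, we determine $V(n)_*K(k(n))$ and the $V(n)$-homotopy of the topological cyclic homology of the ``fraction field'' of $\BPn$.
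\end{abstract}

\maketitle

\section{Introduction}

This paper extends the calculations of Ausoni and Rognes in \cite{AR09} to all chromatic heights. Let $\ell_p$ be the connective $p$-complete Adams summand, with $p\ge5$. Their main result \cite[Theorem~1.2]{AR09}, published in \cite{AR12}, exhibits $V(1)_*K(\ell/p)$ as a free $\F_p[v_2]$-module on $2p^2-2p+8$ generators. They apply it to the iterated cofiber $K(\ff(\ell_p))$ of the square of transfer maps
\[
\begin{CD}
K(\Z/p) @>>> K(\Z_p)\\
@VVV @VVV\\
K(\ell/p) @>>> K(\ell_p).
\end{CD}
\]
Its $v_2$-periodic homotopy has rank $2p^2+6$, and resembles the Galois cohomology of a two-dimensional local field. Before $v_2$ is inverted, their formula depends on a conjectural relation $v_2\cdot\dlog v_1=\lambda_2$.

Fix a prime $p$ and a height $n\ge1$, and put $q=p^{n+1}$. Let $R$ be the $p$-completion of any $E_3$-$MU$-algebra form of $\BPn$. Such forms exist by \cite{HW22}, and $R_*=\Z_p[v_1,\dots,v_n]$. Put $v_0=p$. For $0\le k\le n$ let $Q_k$ be $R/v_k$, with any associative $R$-algebra structure. These exist by base change from $MU/v_k$, see \cite{An08}. For $S\subset\{0,\dots,n\}$ let $R/v_S$ be the tensor product over $R$ of the $Q_k$ with $k\in S$.

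Given disjoint subsets $Z,L\subset\{0,\dots,n\}$, let $K(Z,L)$ be the iterated cofiber of the cube of transfer maps with vertices $K(R/v_{Z\cup S})$, for $S\subset L$. Define $TC(Z,L)$ likewise. Thus the $v_k$ with $k\in Z$ are killed, and the divisors $v_k=0$ with $k\in L$ are removed. We write $F$ for the set of remaining indices. For example, $K(Z,\emptyset)=K(R/v_Z)$, and $R/v_Z$ is a form of $k(n)$ when $Z=\{0,\dots,n-1\}$. Following \cite{AR09}, we use the formal symbol $\ff(R)$ for the case $Z=\emptyset$, $L=\{0,\dots,n\}$.

We write $E(-)$, $P(-)$ and $P_h(-)$ for exterior, polynomial and height~$h$ truncated polynomial algebras over $\F_p$. A class of \emph{bidegree} $(s,w)$ has cohomological degree $s$, weight $w$ and degree $2w-s$. We use symbols with the following bidegrees.
\[
\begin{array}{ccccccc}
\partial&\dlog v_k&\kappa_k&\epsilon_k&\lambda_{k+1}&\xi_{k,a}&v_{n+1}\\
(1,0)&(1,1)&(0,p^k)&(-1,p^k-1)&(1,p^{k+1})&(1,ap^k)&(0,q-1)
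\end{array}
\]
Define bigraded vector spaces $M_k$ and elements $x_k\in M_k$ by
\[
\begin{array}{lll}
M_k=E(\lambda_{k+1}), & x_k=\lambda_{k+1} &\text{for }k\in F,\\
M_k=E(\epsilon_k)\otimes P_p(\kappa_k), & x_k=\bar\epsilon_{k+1}:=\epsilon_k\kappa_k^{p-1} &\text{for }k\in Z,\\
M_k=E(\dlog v_k)\otimes P_p(\kappa_k),\quad & x_k=\dlog v_k &\text{for }k\in L,
\end{array}
\]
and let
\begin{equation}\label{G}
\begin{split}
G(Z,L)={}&E(\partial,x_0,\dots,x_n)\\
&\oplus\bigoplus_{k\notin Z}M_0\otimes\dots\otimes M_{k-1}\otimes
\F_p\{\xi_{k,a}\mid 0<a<p\}\otimes E(x_{k+1},\dots,x_n).
\end{split}
\end{equation}
Our main result combines Theorems~\ref{free} and~\ref{collapse}.

\begin{theorem}\label{main}
Let $n\notin Z$.

\textup{(a)} At every prime $p$, the syntomic cohomology of $TC(Z,L)$ modulo $(p,v_1,\dots,v_n)$ is the free $P(v_{n+1})$-module $P(v_{n+1})\otimes G(Z,L)$.

\textup{(b)} If the Smith--Toda complex $V(n)$ exists at $p$, then
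\[
V(n)_*TC(Z,L)\cong P(v_{n+1})\otimes G(Z,L).
\]
This is an isomorphism of $P(v_{n+1})$-modules if $v_{n+1}$ is realized by a self-map of $V(n)$. The same formula gives $V(n)_*K(Z,L)$ in all sufficiently high degrees.
\end{theorem}

Here syntomic cohomology means the associated graded of the motivic filtration in Definition~\ref{filt}. The complexes $V(1)$, $V(2)$ and $V(3)$ exist for $p\ge3$, $p\ge5$ and $p\ge7$, respectively \cite{To71}. A recent preprint \cite{OAI}, which we do not use, constructs each $V(n)$ at some prime. The two calculations of \cite{AR09} generalize as follows, see Section~7.

\begin{theorem}\label{examples}
Suppose that $V(n)$ exists at $p$. In all degrees,
\begin{align*}
V(n)_*K(k(n))\cong{}&P(v_{n+1})\otimes E(\bar\epsilon_1,\dots,\bar\epsilon_n)\otimes
\F_p\{1,\partial\lambda_{n+1},\lambda_{n+1},\partial v_{n+1}\}\\
&\oplus P(v_{n+1})\otimes E(\epsilon_0,\dots,\epsilon_{n-1})\otimes P_{p^n}(\kappa_0)
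\otimes\F_p\{\xi_{n,a}\mid0<a<p\},
\end{align*}
which has rank $2^n(p^{n+1}-p^n+4)$. The corresponding rank for $V(n)_*TC(\ff(R))$ is $2^n(p^{n+1}+3)$. For $n=1$ and $p\ge5$, the relation $v_2\cdot\dlog v_1=\lambda_2$ holds up to a unit in $\F_p$, for a suitable choice of $\dlog v_1$.
\end{theorem}

The last statement makes Proposition~9.2 and Theorem~9.4 of \cite{AR09} unconditional. Their setting is a case of ours, since $\ell$ is an $E_\infty$-$MU$-algebra form of $BP\langle1\rangle$ \cite[Proposition~6.2.1]{HRW}. We also prove the motivic truncation property for $\ff(R)$, see Corollary~\ref{BL}.

Several cases of Theorem~\ref{main} were known. For $Z=L=\emptyset$, Angelini-Knoll \cite{AK26} proved (a), and proved (b) for $n\le3$, extending \cite{AR02,AKACHR,HRW}. He notes that the formula predicted by Ausoni and Rognes for $n>3$ requires a collapse that is not immediate. For $k(n)$, Angelini-Knoll, Hahn and Wilson \cite{AKHW} computed syntomic cohomology modulo $(p,\dots,v_{n+1})$, and proved (b) for $n=1$. Both \cite{AK26} and \cite{AKHW} allow all $E_1$-$MU$-algebra forms, which we do not. Angelini-Knoll and Bay{\i}nd{\i}r \cite{AKB} determine the orders of many groups $K_i(k(n))$. They record that for $n>1$ no complete calculation was available, even with finite coefficients. Logarithmic models for cofibers of transfer maps are studied in \cite{RSS,Lu25}, and Zha \cite{Zh26} computes logarithmic $THH$ of $\BPn$. We work directly with the transfer maps.

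We use the motivic filtration of Hahn, Raksit and Wilson \cite{HRW}, and their method of first reducing modulo $v_{n+1}$. Detection by the map to $\F_p$ comes from \cite{AR09,AKHW}. Our additional idea is to write the cyclotomic spectrum as a tensor product, with one factor for each $v_k$. Since $Q_0\otimes_R\dots\otimes_RQ_n=\F_p$, B\"okstedt periodicity determines the factors. Multiplicativity of the Frobenius then supplies enough permanent cycles to determine every differential.

Section~2 sets up the cubes and their filtrations. Section~3 computes topological Hochschild homology and the transfer maps, and Section~4 treats the Tate construction. Parts (a) and (b) of Theorem~\ref{main} are proved in Sections~5 and~6. Section~7 specializes to Morava $K$-theory and the fraction field.

\section{Cubes of transfer maps}

Spectra are implicitly $p$-completed, and $\doteq$ denotes equality up to a unit in $\F_p$. We put $I=(p,v_1,\dots,v_n)$ and $v=v_{n+1}$.

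The spectrum $THH(R)$ is an $E_2$-algebra in cyclotomic $THH(MU)$-modules, so its modules form a monoidal category. Tensor products indexed by $k$ are taken in increasing order. Restriction of scalars along $R\to Q_k$ is $R$-linear and preserves perfect modules. It therefore induces a map of cyclotomic $THH(R)$-modules
\[
\trf\colon THH(Q_k)\to THH(R),
\]
whose cofiber we call $\cL_k$. Let $Y_k$ be $THH(R)$, $THH(Q_k)$ or $\cL_k$, according as $k$ lies in $F$, $Z$ or $L$, and put
\[
X=X(Z,L)=Y_0\otimes_{THH(R)}\dots\otimes_{THH(R)}Y_n.
\]
Since $THH$ preserves relative tensor products of algebras, $X$ is the iterated cofiber of the cube with vertices $THH(R/v_{Z\cup S})$. Hence $TC(X)=TC(Z,L)$. If $Z=\{0,\dots,n\}$ then $X=THH(\F_p)$. In arguments of functors we shorten $THH(R)$, $THH(Q_k)$ and $THH(\F_p)$ to $R$, $Q_k$ and $\F_p$.

We recall three results.
\begin{enumerate}
\item There is an evenly faithfully flat map $THH(MU)\to C$ of connective cyclotomic $E_\infty$ rings, bijective on $\pi_0$, with $C$ even \cite[\S\S3--4]{HRW}. Descent along it computes the $MU$-based motivic filtrations.
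\item The ring $\pi_*THH(R/MU)$ is polynomial over $R_*$ on even generators. One of them is $\sigma^2v_{n+1}$, and $t\sigma^2v_{n+1}$ detects $v_{n+1}$ in $THH(R/MU)^{hS^1}$ \cite[Theorem~2.5.4, Lemma~A.4.1]{HW22}.
\item The motivic spectral sequence for $THH(R;\F_p)$ collapses, with initial term
\[
\Lambda=E(\lambda_1,\dots,\lambda_{n+1})\otimes P(\mu),
\]
where $\mu$ has bidegree $(0,q)$ \cite[\S2]{AK26}.
\end{enumerate}
All weights in $\Lambda$ are divisible by $p$. We write $\Lambda^s$ for the part in cohomological degree $s$.

Let $B=B^\bullet$ be the base change to $THH(R)$ of the \v Cech conerve of $THH(MU)\to C$, and write $Y_B=Y\otimes_{THH(R)}B$. The homotopy of $B^m\otimes_{THH(MU)}MU$ is faithfully flat over that of $B^m$ and over that of $THH(R/MU)$. So by (2), each $B^m$ is even, and $v_0,\dots,v_n$ is a regular sequence in $\pi_*B^m$, in any order.

\begin{lemma}\label{null}
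In each cosimplicial degree, $THH(Q_k)_B$ has an exhaustive filtration whose quotients are even suspensions of $B/v_k$. The map $\trf\colon THH(Q_k)_B\to B$ is null as an $S^1$-equivariant $B$-module map, in each cosimplicial degree.
\end{lemma}

\begin{proof}
The cofiber of $R\to Q_k$ is $\Sigma^{2p^k-1}R$. The bar resolution of the bimodule $Q_k$ relative to $R$ therefore filters $THH(Q_k)$ with quotients $\Sigma^{2jp^k}THH(R)/v_k$, for $j\ge0$. The $B$-linear dual of $B/v_k$ has homotopy only in odd degrees. The same follows for the dual of $THH(Q_k)_B$, and then for the homotopy fixed points of that dual.
\end{proof}

Let $t\in\pi_{-2}B^{hS^1}$ be an Euler class, chosen in each cosimplicial degree. The ideal $(t)$ is independent of the choice.

\begin{definition}\label{filt}
Let $\fN=\tau_{\ge2*}B^{hS^1}$ and $\fT=\tau_{\ge2*}B^{tS^1}$. For a factor $Y=Y_k$ define cosimplicial filtered modules
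\[
\fN(Y)=\tau_{\ge2*-1}Y_B^{hS^1},\qquad \fT(Y)=\tau_{\ge2*-1}Y_B^{tS^1}.
\]
Let $\fN(X)$ be the $t$-completed tensor product of the $\fN(Y_k)$ over $\fN$, and let $\fT(X)=\fT\otimes_{\fN}\fN(X)$. The \emph{motivic filtration} on $TC(Z,L)$ is the totalization of the fiber of $\can-\varphi\colon\fN(X)\to\fT(X)$.
\end{definition}

We justify the last sentence. By Lemma~\ref{null}, the modules $\pi_*THH(Q_k)_B$ are Tor-independent, and $(\cL_k)_B$ splits. Checking modulo $t$, we get in each cosimplicial degree
\[
\fN(X)\simeq\bigoplus_{S\subset L}\Sigma^{|S|}\tau_{\ge2(*-|S|)}THH(R/v_{Z\cup S})_B^{hS^1},
\]
and likewise for $\fT(X)$. In particular $\fT(X)$ is $\varphi(t)$-complete, so the tensor product of the Frobenius maps extends over the completion. The formula also shows that the totalized filtrations are complete and exhaustive. Their underlying spectra are $X^{hS^1}$ and $X^{tS^1}$, by descent along the $1$-connective map $THH(MU)\to C$. For $L=\emptyset$ we recover the filtration of \cite{HRW,AKHW}.

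Now pass to associated graded objects, and reduce modulo the invariant ideal $I$ in the derived sense. We obtain cosimplicial commutative $\F_p$-algebras, graded by weight,
\[
\cN=\pi_{2*}B^{hS^1}/I,\qquad \cT=\cN[t^{-1}],\qquad \cA=\cN/t,
\]
and complexes of modules $\cN(X)$, $\cT(X)$ and $\cA(X)$ over them. Their totalizations are denoted $N(X)$, $T(X)$ and $A(X)$. For example, $H^*A(R)=\Lambda$. The \emph{syntomic complex} modulo $I$ is
\[
\Syn(X)=\operatorname{fib}\bigl(\can-\varphi\colon N(X)\to T(X)\bigr).
\]
All of these have external products. Let $\{j\}$ denote raising weights by $j$. By Lemma~\ref{null} there is a cofiber sequence, compatible with $\varphi$,
\begin{equation}\label{residue}
\cN(R)\to\cN(\cL_k)\xrightarrow{\res}\cN(Q_k)\{1\}[-1].
\end{equation}
Its connecting map has bidegree $(2,1)$, and is again denoted $\trf$.

\begin{lemma}\label{mu}
In $\cN$ we have $v=t\mu$, where $\mu$ is a non-zero-divisor modulo $t$ that represents $\mu\in\Lambda$. The element $\varphi(\mu)$ is a unit of $\cT$. Hence $\varphi(t)$ and $v$ generate the same ideal of $\cT$.
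\end{lemma}

\begin{proof}
The first claim follows from (2), (3) and faithful flatness. We may take $v$ to be the coefficient of $x^q$ in the $p$-series $[p](x)$ over $\cN$. The lower coefficients vanish. The higher ones are divisible by $t$, because the formal group over $\cA$ comes from $R_*/I=\F_p$. Thus $[p](t)\equiv t^{q+1}\mu$ modulo $t^{q+2}$.

Since $\varphi(t)$ maps to zero in $B^{tC_p}$, we can write $\varphi(t)=c\,[p](t)$. Then $t\mu=v=\varphi(v)=c\,[p](t)\varphi(\mu)$. The element $ct^q\varphi(\mu)$ has weight $0$, so it lies in $\cN$. By the last equation it is congruent to $1$ modulo $t$. It is therefore a unit.
\end{proof}

For $a\in\Z$ let $N^a(X)=\Tot(t^a\cN\otimes_{\cN}\cN(X))$. The first differential of this filtration is $d_1=t\sigma$, for an operator $\sigma$ of bidegree $(1,1)$ on $H^*A(X)$. For weight reasons $d_1(t)=0$ and $\sigma\Lambda=0$. Hence $\sigma$ is a $\Lambda$-linear differential. It is a derivation for external products.

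\section{Topological Hochschild homology}

We call a $\Lambda$-module \emph{$k$-filtered on} $g_1,\dots,g_r$ if the submodules generated by $g_1,\dots,g_i$ exhaust it, and have successive quotients free of rank one over $\Lambda/\lambda_{k+1}$.

\begin{lemma}\label{kunneth}
For $k\in S$, let $\mathcal M_k$ be a complex of $\cA$-modules with an exhaustive filtration by shifted copies of $\cA$. Assume that the copies are generated in non-negative weights, finitely many in each. If each $H^*\Tot\mathcal M_k$ is $k$-filtered, then the cohomology of $\bigotimes_{k\in S}\mathcal M_k$ is free over $E(\lambda_{k+1}\mid k\notin S)\otimes P(\mu)$, on the products of the generators.
\end{lemma}

\begin{proof}
In each weight only finitely many cells matter. So $\Tot$ takes the tensor product over $\cA$ to the tensor product over $A(R)$. The modules $\Lambda/\lambda_{k+1}$ are Tor-independent, so the K\"unneth spectral sequence collapses to the stated answer.
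\end{proof}

\begin{lemma}\label{Fp}
The $\sigma$-homology of $H^*A(\F_p)$ has dimension $2^n$. The groups $H^*\Syn(\F_p)$ and $H^*(\Syn(\F_p)/v)$ have dimensions $2^{n+1}$ and $2^{n+2}$. The map $A(\F_p)\to T(\F_p)/v$ induced by $\varphi$ is injective on cohomology.
\end{lemma}

\begin{proof}
By \cite[\S IV.4]{NS18}, $THH_*(\F_p)=P(\mu_0)$ and $\pi_*THH(\F_p)^{hS^1}=\Z_p[t,\mu_0]/(t\mu_0-p)$, with $\varphi(\mu_0)=t^{-1}$. Modulo $p$ alone, the syntomic cohomology is $E(\partial)$ and the $\sigma$-homology is $\F_p$.

Inductively, the syntomic cohomology modulo $(p,\dots,v_{l-1})$ is $E(\partial,\bar\epsilon_1,\dots,\bar\epsilon_{l-1})$, and $v_l$ vanishes in it for weight reasons. Reducing modulo $v_l$ therefore tensors all the complexes with $E(\bar\epsilon_l)$. This gives the dimensions. By Lemma~\ref{mu}, $T(\F_p)/v=T(\F_p)/\varphi(t)$, so the last map inverts $\mu_0$ in the free $P(\mu_0)$-module $H^*A(\F_p)$.
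\end{proof}

Let $W_k=THH(Q_k;\F_p)$. The bimodule $\F_p$ is the quotient of $Q_k$ by the $v_l$ with $l\ne k$. By Lemma~\ref{null}, $(W_k)_B$ is even, with homotopy
\[
\cW_k=\pi_{2*}THH(Q_k)_B/I.
\]
In what follows, monomials such as $\kappa_k^a$ are only names for classes.

\begin{proposition}\label{W}
The module $H^*\cW_k$ is $k$-filtered on classes $1,\kappa_k,\dots,\kappa_k^{p-1}$.
\end{proposition}

\begin{proof}
Regard $\F_p\otimes_RQ_k$ as a $Q_k$-bimodule, with left action through $\F_p$. Cyclic invariance gives $THH(Q_k;\F_p\otimes_RQ_k)\simeq THH(R;\F_p)$. The Postnikov sequence of this bimodule yields a cofiber sequence of $THH(R)$-modules
\begin{equation}\label{gysin}
\Sigma^{2p^k-1}W_k\to THH(R;\F_p)\to W_k,
\end{equation}
and hence an exact sequence $0\to\cA\to\cW_k\xrightarrow{y}\cW_k\{p^k\}\to0$.

Filter $\cW_k$ by the kernels of the powers of $y$. The resulting spectral sequence starts with $\Lambda\{\gamma_j\mid j\ge0\}$, where $\gamma_j$ has bidegree $(0,jp^k)$ and $y\gamma_j=\gamma_{j-1}$. Let $r_k\le\infty$ be the length of its first nonzero differential. This differential commutes with $y$, so it is given by $\gamma_{j+r_k}\mapsto\alpha\gamma_j$ for one element $\alpha\in\Lambda^1$ of weight $r_kp^k$.

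If $r_k\le p$, then either $r_k=1$, $k\ge1$ and $\alpha\doteq\lambda_k$, or $r_k=p$ and $\alpha\doteq\lambda_{k+1}$. In the second case the next page is $(\Lambda/\lambda_{k+1})\{\gamma_0,\dots,\gamma_{p-1}\}$, which proves the proposition. It remains to show that $r_k=p$.

We first exclude $r_k=1$. The second map in \eqref{gysin} is obtained by applying the bar construction to the map of augmented $\F_p$-algebras $\F_p\otimes R\to\F_p\otimes Q_k$. The bottom class of its cofiber is the suspension of the bottom class of $H_*(Q_k,R;\F_p)$. The latter lifts to $H_*(Q_k;\F_p)$, because $v_k$ has zero Hurewicz image. So $\gamma_1$ is a permanent cycle, and $r_k\ge2$ for every $k$.

Suppose now that $r_l=p$ for $l<k$, but $r_k>p$. In weights $\le p^{k+1}$, each $\cW_l$ with $l\ge k$ is then a free $\cA$-module on cocycles. In these weights $\bigotimes_{l<k}\cW_l$ is a summand of $\bigotimes_{l\le n}\cW_l$. By Lemma~\ref{kunneth}, $\lambda_{k+1}$ is nonzero in the cohomology of that summand. But $\bigotimes_{l\le n}\cW_l=\pi_{2*}THH(\F_p)_B$ has no higher cohomology, by faithfully flat descent. This is a contradiction.
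\end{proof}

\begin{proposition}\label{Q}
The module $H^*A(Q_k)$ is $k$-filtered on the classes $\epsilon_k\kappa_k^a$, followed by the classes $\kappa_k^a$, for $0\le a<p$. We have $\sigma\kappa_k^a=0$, and
\[
\sigma(\epsilon_k\kappa_k^{a-1})\doteq\kappa_k^a\qquad\text{for }0<a<p.
\]
Finally $\sigma\bar\epsilon_{k+1}=0$ for $k<n$, and $\sigma\bar\epsilon_{n+1}\doteq\mu$.
\end{proposition}

\begin{proof}
The complex $\cA(Q_k)$ is the Koszul complex of $v_0,\dots,v_n$ on $\pi_{2*}THH(Q_k)_B$. The $v_l$ with $l\ne k$ form a regular sequence with quotient $\cW_k$, on which $v_k$ acts as zero. So there is a cofiber sequence
\[
\cW_k\{p^k-1\}[1]\to\cA(Q_k)\to\cW_k.
\]
Its connecting map takes $\kappa_k^a$ to $H^2\cW_k$ in weight $(a-1)p^k+1$. This group is zero. Indeed, for $k\ge1$ all weights in $H^*\cW_k$ are divisible by $p$, and for $k=0$ the higher cohomology starts in weight $p^2$. This proves the first claim.

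For $k\ge1$, the basis elements containing $\epsilon_k$ have weight $-1$ modulo $p$, and the others have weight $0$ modulo $p$. For $k=0$, no $\lambda_l$ occurs below weight $p^2$. It follows that $H^1A(Q_k)$ vanishes in weight $ap^k+1$ for $a<p$. (For $p=2$, note also that $\lambda_l\lambda_m\epsilon_k$ has weight greater than $2^k+1$.) So $\sigma\kappa_k^a=0$. The same weight considerations give
\[
\sigma(\epsilon_k\kappa_k^{a-1})=c_{k,a}\kappa_k^a,\qquad
\sigma\bar\epsilon_{k+1}=0\quad(k<n),\qquad \sigma\bar\epsilon_{n+1}=c\mu,
\]
for some scalars $c_{k,a}$ and $c$.

By Lemma~\ref{kunneth}, $H^*A(\F_p)$ is the tensor product of the $\sigma$-complexes $M_0,\dots,M_{n-1}$ and $M_n\otimes P(\mu)$. Their homology groups have dimensions at least $2,\dots,2$ and $1$. Equality holds throughout only if all the scalars are nonzero. By Lemma~\ref{Fp} the product of these dimensions is $2^n$.
\end{proof}

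\begin{proposition}\label{transfer}
The transfer $H^*A(Q_k)\to\Lambda$ satisfies $\trf(\bar\epsilon_{k+1})\doteq\lambda_{k+1}$. It vanishes on the other $2p-1$ generators.
\end{proposition}

\begin{proof}
By bidegrees, the only other value that could be nonzero is $\trf(\epsilon_k)\in\F_p\{\lambda_k\}$, for $k\ge1$. It is zero, because $\lambda_{k+1}$ annihilates $\epsilon_k$ but not $\lambda_k$. It remains to show that $\lambda_{k+1}$ maps to zero in $H^1A(\cL_k)$. We argue with homotopy groups, in degree $d=2p^{k+1}-1$.

The group $\pi_dTHH(R;\F_p)$ is spanned by $\lambda_{k+1}$. The image of this class in $H^1\cW_k$ is zero. In degree $d$ the group $H^*\cW_k$ is spanned by $\lambda_k\kappa_k^{p-1}$, or is zero if $k=0$, so there is nothing in higher filtration. Thus $\lambda_{k+1}$ maps to zero in $\pi_dW_k$, and the first map in \eqref{gysin} is onto in degree $d$.

Let $M$ be a $Q_k$-bimodule and $M'$ an $R$-bimodule. A map $f\colon M\to M'\otimes_RQ_k$ of $(R,Q_k)$-bimodules has a trace $THH(Q_k;M)\to THH(R;M')$, which is natural in these data \cite{PS13,CP19}. Take $M'=\F_p$ and let $f$ be the identity. There are two choices of $M$.

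The first is $Q_k\otimes_{MU}MU/I$. Its trace is $\trf\otimes_{MU}MU/I$. The second is the bimodule used for \eqref{gysin}. By the triangle identity, its trace is the cyclic invariance equivalence. The two bimodules have the same connected cover $\Sigma^{2p^k-1}\F_p$, and the two maps $f$ agree on it. By naturality, $\trf\otimes_{MU}MU/I$ is onto in degree $d$.

So $\lambda_{k+1}$ maps to zero in $\pi_d(\cL_k\otimes_{MU}MU/I)$. The motivic spectral sequence for this spectrum starts with $H^*A(\cL_k)$, which vanishes for $s<0$ by \eqref{residue}. Differentials raise $s$ by at least $3$, so none hits $H^1$. Hence $\lambda_{k+1}$ is already zero there.
\end{proof}

\begin{corollary}\label{hodge}
For all $Z$ and $L$,
\[
H^*A(X)\cong M\otimes P(\mu),\qquad M=M_0\otimes\dots\otimes M_n.
\]
Modulo $\mu$ this is a tensor product of $\sigma$-complexes. For $k\in L$, the nonzero values of $\sigma$ on $M_k$ are $\sigma\kappa_k^a=\kappa_k^a\dlog v_k$, for $0<a<p$. Moreover, $H^sA(X)$ vanishes in weights $w<s$.
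\end{corollary}

\begin{proof}
By Proposition~\ref{transfer}, $H^*A(\cL_k)$ is an extension of $\ker(\trf)$ by $\Lambda/\lambda_{k+1}$. So it is $k$-filtered on $1$ and lifts of the other $2p-1$ generators for $Q_k$. Choose $\dlog v_k$ with residue $1$. For $0<a<p$ choose $\kappa_k^a$ with residue $\epsilon_k\kappa_k^{a-1}$, and define $\kappa_k^a\dlog v_k=\sigma\kappa_k^a$. Its residue is a unit times $\kappa_k^a$. We have $\sigma\dlog v_k=0$, since $H^2A(\cL_k)$ vanishes in weight $2$. Now apply Lemma~\ref{kunneth}.
\end{proof}

\section{The Tate construction}

Put $\bar T=T(X)/v$. By Lemma~\ref{mu}, it has the multiplicative filtration
\[
D^a=\Tot\bigl((t^a\cN/\mu t^a\cN)\otimes_{\cN}\cN(X)\bigr).
\]
This filtration is complete, and in weight $w$ we have $D^{-w}=\bar T$. Its spectral sequence is finite in each weight, and begins
\[
E_1=P(t^{\pm1})\otimes M,\qquad E_2=P(t^{\pm1})\otimes E(x_0,\dots,x_n).
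\]
We call the exponent of $t$ the \emph{column}; the differential $d_r$ raises it by $r$. A class in $H^*\bar T$ is \emph{represented} by an element $e$ in column $a$ of $E_2$ if it has a lift to $H^*D^a$ with image $e$. By Corollary~\ref{hodge},
\begin{equation}\label{bound}
\text{every class of bidegree $(s,w)$ in $H^*\bar T$ lifts to $H^*D^{s-w}$.}
\end{equation}

By Lemma~\ref{mu}, the Frobenius induces a multiplicative map $\bphi\colon A(X)\to\bar T$, and $\bphi(\mu)$ is a unit represented by a multiple of $t^{-q}$. Define the \emph{defect} of a monomial additively, starting from
\begin{gather*}
\delta(\kappa_k^a)=\delta(\kappa_k^a\dlog v_k)=ap^k,\qquad
\delta(\epsilon_k\kappa_k^a)=(a+1-p)p^k,\\
\delta(\lambda_{k+1})=0,\qquad\delta(\mu)=q.
\end{gather*}

\begin{lemma}\label{frob}
Let $g$ be a basis element of $M_k$. Then $\bphi(g)$ is represented by a unit times $t^{-\delta(g)}$ if $g$ has even degree, and by a unit times $t^{-\delta(g)}x_k$ if $g$ has odd degree.
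\end{lemma}

\begin{proof}
Let $k\in Z$. The image of $g$ in $H^*A(\F_p)$ is nonzero by Corollary~\ref{hodge}. So $\bphi(g)$ has nonzero image in $H^*\bar T(\F_p)$, by Lemma~\ref{Fp}. For odd $g$ we use that the $E_2$-term for $Q_k$ is $P(t^{\pm1})\{x_k\}$ in degree $s=-1$. For even $g$, the class $\bphi(g)$ lifts to $D^{-\delta(g)}$ by \eqref{bound}. Its coefficient there is nonzero, because the $E_2$-term for $\F_p$ is $P(t^{\pm1})$ in degree $s=0$.

Let $k\in L$. For $g=\kappa_k^a$ with $a>0$, the class $\bphi(g)$ has nonzero residue, and $E_2$ is $P(t^{\pm1})$ in degree $s=0$. For $g=\kappa_k^a\dlog v_k$, use \eqref{bound} and read off the coefficient from the residue.

For $k\in F$, apply the transfer to $\bphi(\bar\epsilon_{k+1})$.
\end{proof}

Let $u_k\in\F_p^\times$ be the unit for which $u_kx_k$ represents $\bphi(x_k)$. The proof shows that $u_k=1$ for $k\in L$, and that $u_k$ is the same for $k\in F$ as for $k\in Z$.

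\begin{lemma}\label{dt}
In the spectral sequence for $R$, the class $t^{p^k}$ survives to $E_{p^{k+1}}$, and
\[
d_{p^{k+1}}(t^{p^k})\doteq t^{p^k+p^{k+1}}\lambda_{k+1}\qquad\text{for }0\le k\le n.
\]
\end{lemma}

\begin{proof}
Since $\Lambda^1$ vanishes below weight $p$, we can choose $t$ in cosimplicial degree $0$ so that its two cofaces agree modulo $t^{p+1}$. Taking $p^k$-th powers shows that $t^{p^k}$ survives, with differential a scalar multiple of the stated class.

By Lemma~\ref{frob} and Proposition~\ref{transfer}, a unit times $t^{p^k}\lambda_{k+1}$ represents
\[
\trf\bphi(\epsilon_k\kappa_k^{p-2})=\bphi\trf(\epsilon_k\kappa_k^{p-2})=0.
\]
So $t^{p^k}\lambda_{k+1}$ is hit by a differential. The only possible source is $t^{p^k-p^{k+1}}$. Hence the scalar is nonzero.
\end{proof}

For $S\subset\{0,\dots,n\}$ and $j\in\Z$ put
\[
x_S=\prod_{k\in S}x_k,\qquad z(S)=\sum_{k\in S\cap Z}(p-1)p^k,\qquad e_{S,j}=t^{z(S)-j}x_S.
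\]
The $e_{S,j}$ form a basis of $E_2$. Let $j_0,\dots,j_n$ be the base $p$ digits of $j$ modulo $q$. Call $j$ \emph{admissible} if $j_k=0$ for all $k\in F$.

For admissible $j$, let $g_{S,j}$ be the monomial $\mu^{\lfloor j/q\rfloor}g_0\cdots g_n$ in which $g_k\in M_k$ has $\kappa_k$-exponent $j_k$, and has odd degree exactly when $k\in S$. Its defect is $j-z(S)$. The $g_{S,j}$ with $j\ge0$ form a basis of $H^*A(X)$.

\begin{theorem}\label{tate}
For admissible $j$, the class $\bphi(g_{S,j})$ is represented by a unit times $e_{S,j}$. These classes form a basis of $E_\infty$. If $j$ is not admissible, let $k\in F$ be minimal with $j_k\ne0$. Then
\[
d_{p^{k+1}}(e_{S,j})\doteq e_{S\cup\{k\},\,j-p^{k+1}}\qquad\text{for }k\notin S,
\]
and these are all the differentials after $d_1$.
\end{theorem}

\begin{proof}
The first claim follows from Lemma~\ref{frob} by taking products. In particular, the admissible $e_{S,j}$ are permanent cycles.

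If $k\notin F$, then $\lambda_{k+1}$ acts as zero on $E_2$. It suffices to check this for the factor $Y_k$. There the $\sigma$-homology is $E(\lambda_l\mid l\ne k+1)\otimes E(x_k)$, which is zero in the bidegrees of $\lambda_{k+1}$ and $\lambda_{k+1}x_k$.

Assume inductively that $E_{p^k+1}$ has as a basis the $e_{S,j}$ with $j_l=0$ for all $l\in F$, $l<k$. Write such a $j$ as $j'+bp^k$ with $0\le j'<p^k$. Then $j'$ is admissible, and $e_{S,j}=t^{-bp^k}e_{S,j'}$. By Lemma~\ref{dt} and the module structure, the next possible differential is
\[
d_{p^{k+1}}(e_{S,j})\doteq j_k\,t^{p^{k+1}}\lambda_{k+1}e_{S,j}.
\]
For $k\notin F$ it is zero. For $k\in F$ it is the stated differential, and its homology is spanned by the classes with $j_k=0$. After the step $k=n$, only admissible classes remain.
\end{proof}

\section{Syntomic cohomology}

The exact sequence $0\to t\cN/\mu t\cN\to\cN/v\to\cA\to0$ gives a cofiber sequence $D^1\to N(X)/v\to A(X)$. Modulo $v$, the Frobenius factors through $A(X)$, while $\can$ restricts to the natural map $D^1\to\bar T$. Hence
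\begin{equation}\label{psi}
\Syn(X)/v\simeq\operatorname{fib}\bigl(\psi=\can-\bphi\colon A(X)\to\bar T/D^1\bigr).
\end{equation}
We write $\partial$ for the connecting map from $\bar T/D^1$ or $\bar T$. We also abbreviate
\[
M_{<k}=M_0\otimes\dots\otimes M_{k-1},\qquad E_{>k}=E(x_{k+1},\dots,x_n).
\]

\begin{proposition}\label{modv}
For all disjoint $Z$ and $L$, we have $H^*(\Syn(X)/v)\cong G(Z,L)$. A basis consists of
\begin{enumerate}
\item[(i)] classes $x_S$ mapping to $x_S\in H^*A(X)$, and the classes $\partial x_S$;
\item[(ii)] for $k\in L$, the classes $\partial\bphi(\kappa_k^ag)$;
\item[(iii)] for $k\in F$, classes $\partial y$, where $y\in H^*(\bar T/D^1)$ has the same leading term as $t^{-ap^k}\bphi(g)$.
\end{enumerate}
Here $0<a<p$, and $g$ runs through the monomial basis of $M_{<k}\otimes E_{>k}$.
\end{proposition}

\begin{proof}
Truncate the spectral sequence of Theorem~\ref{tate} to the columns $\le0$, so that it converges to $H^*(\bar T/D^1)$. Column $0$ of its $E_\infty$-term is $M/\sigma M$, since no $x_S$ is hit. The negative columns contain the admissible $e_{S,j}$ with $j>z(S)$. They also contain the \emph{crossing classes}, that is, the sources in negative columns of differentials that land in positive columns.

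If $\delta(g_{S,j})>0$, then $\psi(g_{S,j})$ has leading term a unit times $e_{S,j}$. So the monomials of positive defect cancel exactly the admissible classes in negative columns. The other monomials lie in $M$, and $\psi$ maps them to the subgroup $M/\sigma M$. We have $\psi(g)=g$ if $\delta(g)<0$. The monomials of defect $0$ are the $x_S$, and $\psi(x_S)=(1-u_S)x_S$, where $u_S=\prod_{k\in S}u_k$.

For $k\notin F$ write $M_k=E(x_k)\oplus C_k\oplus\sigma C_k$. Here $C_k$ is spanned by the $\epsilon_k\kappa_k^{a-1}$ if $k\in Z$, and by the $\kappa_k^a$ if $k\in L$, for $0<a<p$. Sorting monomials by their last factor outside $E(x_k)$ gives
\[
M=E(x_0,\dots,x_n)\oplus\bigoplus_{k\notin F}M_{<k}\otimes(C_k\oplus\sigma C_k)\otimes E_{>k}
\]
as complexes. Therefore
\[
M/\sigma M\cong E(x_0,\dots,x_n)\oplus\bigoplus_{k\notin F}M_{<k}\otimes C_k\otimes E_{>k}.
\]
Defects in $M_{<k}$ have absolute value less than $p^k$. So on the $k$-th summand of $M$, the sign of the defect is that of the $k$-th factor. Hence the monomials of negative defect span precisely $\bigoplus_{k\in Z}M_{<k}\otimes C_k\otimes E_{>k}$.

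It follows that $\ker\psi$ has as a basis the $x_S$ with $u_S=1$. A basis of $\cok\psi$ consists of the same $x_S$, the monomials of $M_{<k}\otimes C_k\otimes E_{>k}$ for $k\in L$, and the crossing classes. For $Z=\{0,\dots,n\}$ the total dimension is $2^{n+2}$, by Lemma~\ref{Fp}. This forces $u_k=1$ for $k\in Z$, and hence in all cases. Since $\can$ and $\bphi$ agree in $\cok\psi$, we obtain (i) and (ii).

A crossing class is an $e_{S,j}$ with $0<j-z(S)<p^{k+1}$ and $k\notin S$, where $k\in F$ is minimal with $j_k\ne0$. Write $z(S)=z'+z''$, with $0\le z'<p^k$ and $z''$ divisible by $p^{k+1}$. Given that $j_k\ne0$, the inequality is equivalent to $p^k\le j-z''<p^{k+1}$. Thus $j=ap^k+j'+z''$, with $0<a<p$ and $j'\in[0,p^k)$ admissible. The monomials $g_{S,j'+z''}$ run through the basis of $M_{<k}\otimes E_{>k}$. This gives (iii).

The classes in (ii) and (iii) have the bidegrees of the $\xi_{k,a}g$ in \eqref{G}.
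\end{proof}

Multiplication by $v$ raises the $t$-adic filtration, so $\Syn(X)$ is $v$-complete. By the proposition, $\Syn(X)$ therefore vanishes in negative weights. In particular,
\begin{equation}\label{low}
\Syn(X)\simeq\Syn(X)/v\quad\text{in weights }w<q-1.
\end{equation}

\begin{lemma}\label{torsion}
If $n\in Z$, then $H^*\Syn(X)[v^{-1}]=0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{Q}, the $\sigma$-homology of $H^*A(X)$ is finite. Say it lies in weights $\le b$. Consider the $t$-adic spectral sequences for $T(X)$ and $N(X)$. Apart from column $0$ for $N(X)$, their $E_2$-terms consist of classes $t^ah$ with $h$ of weight $\le b$. A nonzero multiple of $v^m=t^m\mu^m$ would be detected by some $t^ah$ with $h$ of weight $\ge mq$, and with $a\ge m$ in the case of $N(X)$. So $v^m$ annihilates both cohomology groups when $mq>b$.
\end{proof}

\begin{theorem}\label{free}
If $n\notin Z$, then $H^*\Syn(X)\cong P(v)\otimes G(Z,L)$.
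\end{theorem}

\begin{proof}
First let $n\in L$. It suffices to lift the basis in Proposition~\ref{modv} to $\Syn(X)$, for then $v$ acts injectively. The obstruction for a class of weight $w$ has weight $w-q+1$. Put
\[
\rho=p+\dots+p^n\le q-2.
\]
The weights in $M_l$ are at most $p^{l+1}$, and $x_n$ has weight $1$. So the classes (ii) and (iii) with $k<n$ have weight at most $\rho$, and lift by \eqref{low}. The classes (i) have weight at most $\rho+1$. If such a class has weight $q-1$, it contains $\lambda_1\cdots\lambda_n\dlog v_n$. Its obstruction then has weight $0$ and $s\ge3$, and that group is zero.

The classes $\partial\bphi(g_0\cdots g_n)$ in (ii) with $k=n$ have weight at most $\rho+(p-1)p^n<2q-2$. By \eqref{low} it suffices to show that they are annihilated by the primary $v$-Bockstein $\beta$. This is a derivation of bidegree $(1,1-q)$.

If $g_l=x_l$, then $g_l$ lifts to $\Syn(Y_l)$ by \eqref{low}, so $\beta\bphi(g_l)=0$. Otherwise the bidegree $(s,w)$ of $g_l$ satisfies $w-s\le(p-1)p^l$, and $\beta\bphi(g_l)$ lifts to $D^{q-(p-1)p^l}$ by \eqref{bound}. In every case $\bphi(g_l)$ lifts to $D^{-(p-1)p^l}$, by Lemma~\ref{frob}. Since
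\[
q-\sum_{l=0}^n(p-1)p^l=1,
\]
the class $\beta\bphi(g_0\cdots g_n)$ lifts to $D^1$. It is therefore annihilated by $\partial$, as required.

Now let $n\in F$. Let $X'$ and $X''$ be obtained by moving $n$ to $L$ and to $Z$, respectively. By \eqref{residue} there is a cofiber sequence
\[
\Syn(X)\to\Syn(X')\to\Syn(X'')\{1\}[-1].
\]
By Lemma~\ref{torsion}, the finitely generated $P(v)$-module $H^*\Syn(X)$ has rank $\dim G(Z,L\cup\{n\})$. By \eqref{G} this equals $\dim G(Z,L)$. The rank is $\dim\cok(v)-\dim\ker(v)$, whereas Proposition~\ref{modv} gives $\dim G(Z,L)=\dim\cok(v)+\dim\ker(v)$. So $\ker(v)=0$.
\end{proof}

\section{Passage to $V(n)$-homotopy}

Assume that $V(n)$ exists. Then so do its skeleta $V(j)$, for $j<n$. It is known that $V(1)$, $V(2)$ and $V(3)$ do not exist at $p=2$, $3$ and $5$, respectively \cite{To71,Ra86}, and that $V((p+1)/2)$ does not exist for $p\ge7$ \cite{Na10}. Hence $p$ is odd and $n\le2p-4$.

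Let $\fil\bS$ and $\fil V(n)$ be defined by the functor $\Tot\tau_{\ge2*}(MU^{\otimes\bullet+1}\otimes-)$. Then $\gr V(n)=\gr\bS/I$. Since $\fil\bS$ is the even filtration of the sphere \cite{HRW}, everything in Definition~\ref{filt} is $\fil\bS$-linear. Tensoring with $\fil V(n)$ gives the motivic spectral sequence
\[
H^*\Syn(X)\Longrightarrow V(n)_*TC(Z,L).
\]
Its differentials have bidegrees $(2r+1,r)$ for $r\ge1$. For $n\notin Z$ it is concentrated in $-|Z|\le s\le n+2-|Z|$. So it converges strongly, and only $r\le p-2$ can occur.

We do not assume that $V(n)$ is a ring spectrum. Instead we use sparseness to get products in this range, an idea taken from Pstr\k{a}gowski \cite{Ps21}. Let $\tau$ be the structure map of a filtered spectrum, and put
\[
U=\fil V(n)/\tau^{p-1}.
\]
The ring $\gr\bS$ is concentrated in weights divisible by $p-1$. Consider the $\fil\bS/\tau^{p-1}$-modules whose base change to $\gr\bS$ has the same property. Base change is a symmetric monoidal equivalence from these to the $\gr\bS$-modules concentrated in such weights. Indeed, both categories are generated by the free modules in such weights, and the mapping spectra between these agree. Consequently $U$ is a commutative algebra containing a class $v$. Also $U/v$ is a commutative $U$-algebra, and its Bockstein $\beta$ is a derivation.

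We write $\wt N^a$, $\wt T$, $\wt A$ and $\wt\Syn$ for the filtered versions of our complexes, tensored with $U$. Here $\wt N^a$ is defined by the powers of the invertible $\fN$-module $\ft=\operatorname{fib}(\fN\to\tau_{\ge2*}B)$. We say that a class \emph{lifts} if it comes from the corresponding complex with a tilde. The obstructions to lifting a class of bidegree $(s,w)$ have bidegrees
\[
(s+2r+1,\,w+r),\qquad 1\le r\le p-2.
\]
The letter $r$ has this range from now on. We must show that all of $H^*\Syn(X)$ lifts.

\begin{lemma}\label{maps}
The maps $\bphi$ and $\partial$ lift to maps
\[
\wt A\to\wt T/v\qquad\text{and}\qquad\Sigma^{-1}(\wt T/\wt N^1)/v\to\wt\Syn/v.
\]
\end{lemma}

\begin{proof}
The algebra $\Lambda$ vanishes in the bidegrees $(0,q-1)$ and $(2r,q-1+r)$. So $v$ maps to zero in $\wt A(R)$, and comes from a class $v'$ in $\wt N^1(R)$. The class $\varphi(v')$ trivializes the invertible module $\varphi^*\ft\otimes U$, since it does so modulo $\tau$ by Lemma~\ref{mu}. Thus $\varphi\colon\ft\otimes U\to\fT\otimes U$ factors through multiplication by $v$.

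This gives a nullhomotopy of the composite to $\fT\otimes U/v$, which extends $U/v$-linearly over $\ft\otimes U/v$. Tensoring with $\fN(X)$ and totalizing gives the two maps. Modulo $\tau$ they agree with the earlier ones, since a nullhomotopy of a map of discrete cosimplicial modules is unique.
\end{proof}

In the next two lemmas we assume $n\in L$.

\begin{lemma}\label{lifts}
\textup{(a)} Each $x_k$ lifts to $\wt\Syn(Y_k)$.

\textup{(b)} All of $H^*A(Y_k)$ lifts.

\textup{(c)} For $k<n$ and $\alpha=-ap^k$, the class $t^\alpha$ lifts to $\wt N^\alpha(R)/\wt N^{\alpha+p^{k+1}}(R)$.
\end{lemma}

\begin{proof}
(a) The obstructions have weight less than $q-1$, so we can read them off from \eqref{G}.

For $\lambda_{k+1}$ they have bidegree $(2r+2,p^{k+1}+r)$. The only possible generator of that weight for $R$ is $\xi_{0,r}\lambda_{k+1}$, which has $s=2$.

For $\dlog v_k$ they have bidegree $(2r+2,1+r)$. A generator for $\cL_k$ of weight less than $p$ contains no $\lambda_l$, so it has $s\le2$.

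For $\bar\epsilon_{k+1}$ they have bidegree $(2r,p^{k+1}-1+r)$. A generator for $Q_k$ with $s\ge2$ contains some $\lambda_l$. If it involves only $\partial$, $\lambda_1,\dots,\lambda_k$ and the $\xi_{l,a}$ with $l<k$, its weight is less than $p^{k+1}$. Otherwise its weight is at least $p^{k+1}+p-1$.

(b) All of $\Lambda$ lifts, since its weights are divisible by $p$. For $Q_k$ we claim:
\begin{equation}\label{gap}
\parbox{0.8\textwidth}{In weight $cp^k+e$, with $0\le c\le p$ and $-1\le e\le p-2$, the group $H^sA(Q_k)$ is zero if $s\ge2$, or if $s=1$ and $e\ne0$.}
\end{equation}
For $k=0$, no $\lambda_l$ occurs in these weights. For $k\ge1$, only $\lambda_1,\dots,\lambda_k$ can occur. Reducing the weight modulo $p$ shows that $e=-1$ if $\epsilon_k$ occurs, and $e=0$ otherwise. So the product of the $\lambda_l$ that occur has weight divisible by $p^k$, and equals $1$ or $\lambda_k$. This proves \eqref{gap}.

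The obstructions for the generators for $Q_k$ vanish by \eqref{gap}. Those for $\cL_k$ have zero residue by \eqref{gap}, and $\Lambda/\lambda_{k+1}$ vanishes in their bidegrees.

(c) The class exists modulo $\tau$ by Lemma~\ref{dt}. In weight $ap^k+r$, the $t$-adic spectral sequence for this subquotient starts with classes $t^{-j}\lambda$. Here $\lambda$ runs through the monomials in $\Lambda$ of positive weight at most $p^{k+1}$. If $s\ge2$, then $\lambda\in E(\lambda_1,\dots,\lambda_k)$ and $j\equiv r$ modulo $p$. On these classes $d_p$ is a unit times multiplication by $t^p\lambda_1$, by Lemma~\ref{dt}. So the cohomology vanishes for $s\ge3$, which is where the obstructions lie.
\end{proof}

\begin{lemma}\label{filtlift}
For each basis element $g$ of $M_k$, the class $\bphi(g)$ has a lift $y(g)$ in $\wt T(Y_k)/v$ that comes from $\wt N^{-\delta(g)}/v$. It can be chosen so that $\beta y(g)$ comes from $\wt N^{q-(p-1)p^k}/v$.
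\end{lemma}

\begin{proof}
For $g=x_k$, take the image of the syntomic class in Lemma~\ref{lifts}(a). Its Bockstein is zero.

Let $g\ne x_k$. A lift $y(g)$ exists by Lemmas~\ref{maps} and~\ref{lifts}(b). Statement \eqref{bound} remains true for the filtration $\wt N^a/v$ of $\wt T/v$, because $H^s(A/v)$ vanishes in weights less than $s$, and the higher layers shift bidegrees by $(2r,r)$. This proves the claim about $\beta y(g)$, for any lift. It also proves the first claim, except for $g=\epsilon_k\kappa_k^{b-1}$ with $k\in Z$ and $0<b<p$.

In that case put $\alpha=-\delta(g)=(p-b)p^k$. We must arrange that $y(g)$ maps to zero in $(\wt T/\wt N^\alpha)/v$. Since $k<n$, neither $v$ nor $\mu$ contributes in the weights and columns concerned, and $(T/N^\alpha)/v=\bar T/D^\alpha$ there. The image of $y(g)$ is zero modulo $\tau$, by Lemma~\ref{frob}. Its remaining layers lie in $H^{2r-1}(\bar T/D^\alpha)$, in weight $bp^k-1+r$.

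For $k=0$ these groups are zero, since no $\lambda_l$ occurs. For $k\ge1$ we compute them by truncating Theorem~\ref{tate}. Column $\alpha-1$ contributes nothing, by \eqref{gap}. In the lower columns, $E_2$ is spanned by classes $t^{-j}\lambda$, with $\lambda$ a product of $2r-1$ of $\lambda_1,\dots,\lambda_k$. The differentials of length at most $p^k$ on these classes stay in the columns below $\alpha$. So a survivor has $j$ divisible by $p^k$. This forces $r=1$, $\lambda=\lambda_k$ and $j=(b-1)p^k$.

The only possible error is therefore a multiple of $\tau\bphi(\lambda_k\kappa_k^{b-1})$. The class $\bphi(\lambda_k\kappa_k^{b-1})$ lifts, by Lemmas~\ref{maps} and~\ref{lifts}(b). So we can subtract the error from $y(g)$.
\end{proof}

\begin{theorem}\label{collapse}
If $V(n)$ exists and $n\notin Z$, the motivic spectral sequence for $V(n)_*TC(Z,L)$ collapses.
\end{theorem}

\begin{proof}
Let $n\in L$. For a monomial $g=g_0\cdots g_n$ put $y(g)=y(g_0)\cdots y(g_n)$. It comes from $\wt N^{-\delta(g)}/v$.

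We first lift a basis as in Proposition~\ref{modv} to $\wt\Syn(X)/v$. The classes (i) lift by Lemma~\ref{lifts}(a) and products. The classes (ii) lift to $\partial y(\kappa_k^ag)$. For (iii), multiply $y(g)$ by the class in Lemma~\ref{lifts}(c). This gives a class in
\[
(\wt N^c/\wt N^{c+p^{k+1}})/v,\qquad c=-ap^k-\delta(g).
\]
Here $c+p^{k+1}\ge1$, so we can map it to $(\wt T/\wt N^1)/v$ and apply $\partial$.

Next we lift from $\wt\Syn(X)/v$ to $\wt\Syn(X)$. These agree in weights $w\le q-p$, by \eqref{low}. Since $p$ is odd, $\rho+1\le q-p$. This takes care of all classes except those in (ii) with $k=n$. Their obstructions have weight at most $\rho+1-p^n$, so it again suffices to show that $\beta\partial y(\kappa_n^ag)=0$. By Lemma~\ref{filtlift} and the Leibniz rule, $\beta y(\kappa_n^ag)$ comes from $\wt N^1/v$, as in the proof of Theorem~\ref{free}. So $\partial$ annihilates it.

Modulo $\tau$, the resulting classes generate $H^*\Syn(X)$ over $P(v)$. Since $v$ lifts, every class lifts, and the spectral sequence collapses.

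If $n\in F$, move $n$ to $L$. The induced map of spectral sequences is injective on initial terms, by Lemma~\ref{torsion} and Theorem~\ref{free}. So its source collapses too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (a) is Theorem~\ref{free}, and the formula in (b) follows from Theorem~\ref{collapse}. A self-map realizing $v_{n+1}$ induces multiplication by $v$ on the spectral sequence, so the abutment is free over $P(v_{n+1})$.

By \cite{HM97,DGM}, the trace $K(R/v_S)\to TC(R/v_S)$ has cofiber $\Sigma^{-1}H\Z_p$ for each $S$. So the cofiber of $K(Z,L)\to TC(Z,L)$ has bounded $V(n)$-homotopy.
\end{proof}

\section{Morava $K$-theory and the fraction field}

\begin{proposition}\label{dlog}
Let $\lambda_{n+1}\in H^1\Syn(R)$ be any class mapping to $\lambda_{n+1}\in\Lambda$. There is a class $\dlog v_n\in H^1\Syn(\cL_n)$ with residue $1$ such that
\[
v_{n+1}\cdot\dlog v_n\doteq\lambda_{n+1}.
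\]
\end{proposition}

\begin{proof}
The space $G(\emptyset,\{n\})$ is zero in bidegree $(1,q)$. So the image of $\lambda_{n+1}$ in $H^1\Syn(\cL_n)$ equals $v\eta$, for some $\eta$ of weight $1$. The residue of $\eta$ is a scalar. If it were zero, then $\eta$ would come from $R$. The map $H^*\Syn(R)\to H^*\Syn(\cL_n)$ is injective, so $\lambda_{n+1}$ would be divisible by $v$ in $H^*\Syn(R)$. This is impossible, since $v$ maps to zero in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}]
Let $Z=\{0,\dots,n-1\}$. By Proposition~\ref{modv}, the $2^{n+1}$ classes $x_S$ and $\partial x_S$ with $S\subset Z$ have independent images in $H^*\Syn(\F_p)$. By Lemma~\ref{Fp} they span it. So $V(n)_*TC(k(n))\to V(n)_*TC(\F_p)$ is onto, by Theorem~\ref{collapse}.

The map $TC(\F_p)\to\Sigma^{-1}H\Z_p$ has a section. Therefore $V(n)_*K(k(n))$ is the kernel of a surjection
\[
V(n)_*TC(k(n))\to\Sigma^{-1}E(\bar\epsilon_1,\dots,\bar\epsilon_n).
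\]
This replaces $\partial$ by $\partial v_{n+1}$, as in \cite[Theorem~8.10]{AR09}, and gives the stated formula.

For $\ff(R)$, the dimension of \eqref{G} is
\[
2^{n+2}+2^n\sum_{k=0}^n(p-1)p^k=2^n(q+3).
\]
Finally, let $n=1$. In degree $2p^2-1$, the group $H^*\Syn(\cL_1)$ is concentrated in $s=1$. So the relation in Proposition~\ref{dlog} holds in $V(1)_*TC(\emptyset,\{1\})$, and hence in $V(1)_*TC(\ff(\ell_p))$.
\end{proof}

The motivic truncation property of $\mathbb Q_p$, which motivates \cite{AR09}, has the following analogue. See also Rognes' conjectures in \cite[\S5]{Ro14}.

\begin{corollary}\label{BL}
Let $p$ be any prime. The dimension of $H^s\Syn(\ff(R))[v_{n+1}^{-1}]$ in weight $w$ is
\[
\binom n{s-1}+
\begin{cases}
\binom{n+1}s&\text{if }w\equiv s\pmod{q-1},\\[2pt]
\binom{n+1}{s-1}&\text{if }w\equiv s-1\pmod{q-1},\\[2pt]
0&\text{otherwise.}
\end{cases}
\]
The localization map from $H^s\Syn(\ff(R))$ is injective, and it is bijective in weights $w\ge s$. In weights $w<s$, its source is spanned by $\partial\cdot E(\dlog v_0,\dots,\dlog v_n)$.
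\end{corollary}

\begin{proof}
In cohomological degree $s$, the summand of \eqref{G} indexed by $k$ has dimension $\binom n{s-1}$ in each weight $j+s-1$ with $p^k\le j<p^{k+1}$. As $k$ varies, these weights fill the interval $[s,s+q-2]$, which is one period of $v_{n+1}$. The remaining generators are the monomials in the $\dlog v_k$, which have $w=s$, and their $\partial$-multiples, which have $w=s-1$.
\end{proof}

\begin{remark}
For $n=1$, these cohomological degrees are the ones proposed in \cite[Figure~10.3]{AR09}. For every $n$, the dimensions are invariant under $(s,w)\mapsto(n+2-s,n+1-w)$, as Tate--Poitou duality for an $(n+1)$-dimensional local field would predict. We have not constructed a product on $\Syn(\ff(R))$, so we do not claim the perfect pairing of \cite[Conjecture~10.6]{AR09}.
\end{remark}

\end{document}
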